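# A short proof of two-sided heat kernel bounds for Liouville Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andres, Kajino, Kavvadias and Miller proved upper and lower bounds, sharp up to polylogarithmic factors in the exponent, for the heat kernel of Liouville Brownian motion on the $\sqrt{8/3}$-quantum sphere. We give a short proof that works directly with the Gaussian free field. It uses no SLE, Lévy processes or Brownian map, and it gives the theorem for every $\gamma\in(0,2)$.

## 1. Introduction

Fix $\gamma\in(0,2)$. Let $\mathbb S$ be a $\gamma$-quantum sphere [DMS], conformally identified with the round sphere. Let $\mu$ be its area measure and $d$ its Liouville quantum gravity (LQG) metric. Let $X$ be Liouville Brownian motion on $\mathbb S$, and let $p_t(u,v)$ be its jointly continuous transition density with respect to $\mu$. Write $\beta=d_\gamma>2$ for the dimension exponent of $\gamma$-LQG [DZZ, DG]. For $\gamma=\sqrt{8/3}$ we have $\beta=4$.

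**Theorem 1.** *There is a deterministic $\kappa=\kappa(\gamma)$ with the following property. For almost every $\gamma$-quantum sphere there are $c\in(0,1)$ and $C<\infty$ such that, for all $u,v\in\mathbb S$ and with $R=d(u,v)$,*

$$p_t(u,v)\le \frac{C\log(1/t)}{t}\exp\Big(-c\Big(\frac{R^\beta}{t}\Big)^{\frac1{\beta-1}}\log^{-\kappa}\Big(e+\frac Rt\Big)\Big)\qquad(0<t\le\tfrac12),\tag{1}$$

$$p_t(u,v)\ge \exp\Big(-\Big(\frac{R^\beta}{t}\Big)^{\frac1{\beta-1}}\log^{\kappa}\frac Rt\Big)\qquad(0<t<cR),\tag{2}$$

$$p_t(u,u)\ge c\,t^{-1}\log^{-\kappa}(1/t)\qquad(0<t\le\tfrac12).\tag{3}$$

### Previous results

Liouville Brownian motion was constructed in [GRV1, Be], and its heat kernel in [GRV2]. Continuity and bounds in the Euclidean metric were proved in [MRVZ, AK]. The on-diagonal bound $Ct^{-1}\log(1/t)$ is due to [AK]. The exponent of $t$ in $\log p_t(u,v)$ for fixed $u,v$ was found in [DZZ]. For all $\gamma$, Ang, Falconet and Sun [AFS] showed that metric balls have volume $r^{\beta+o(1)}$, with a corresponding result in probability for exit times. Sharper volume bounds for $\gamma=\sqrt{8/3}$ are in [LG, AKKM].

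For $\gamma=\sqrt{8/3}$, Theorem 1 is the main result of Andres, Kajino, Kavvadias and Miller [AKKM, Theorems 1.1 and 1.2], who have $\log^\kappa(1/t)$ in the prefactor of (1). To my knowledge theirs is the only previous proof. It takes about 130 pages and rests on the breadth-first exploration of the Brownian map, a percolation argument for $\mathrm{SLE}_6$ hulls, and estimates for stable processes. The authors remark that they do not expect their methods to give equally sharp bounds for other $\gamma$.

### What is new

The proof below is new and uses no result of [AKKM]. The case $\gamma\neq\sqrt{8/3}$ of Theorem 1 is also new, as are the polylogarithmic volume bounds in that case.

The argument rests on two elementary lemmas (Section 3). The first says that events in annuli with bounded overlap are independent up to a fixed Hölder exponent, whatever the sizes of the annuli. The second is a counting lemma that produces many disjoint annuli. From these we obtain:

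* a volume upper bound, by one moment computation (Section 4);
* a cover of every path by logarithmically many discs with "good" boundaries, by a Peierls argument (Section 5).

The cover gives an exit time bound and a Harnack inequality (Section 6). The rest of the proof is deterministic (Section 7).

Covering paths by good annuli is a standard device for the LQG metric [GM3, GM1]. The idea of making the diffusion lose time in good annuli is that of [AKKM].

## 2. Background and the key estimates

**Notation.** We write $D(z,s)$ for an open Euclidean disc, $A(z;s,s')$ for an open Euclidean annulus, and $B(x,r)$ for an open $d$-ball. The symbol $\operatorname{diam}$ always refers to $d$, and $\operatorname{osc}$ means supremum minus infimum. Put $L(r)=\log(e+1/r)$ and $Q=2/\gamma+\gamma/2$.

The symbols $\mathbf P,\mathbf E$ refer to the field and $P_x,E_x$ to the diffusion. Constants $c,C$ may change from line to line. They are deterministic in Sections 3–5 and may be random elsewhere.

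Let $h$ be the whole-plane Gaussian free field, with circle averages $h_s(z)$ and $h_1(0)=0$. For a test function $\psi$ of mean zero,

$$\operatorname{Var}(h,\psi)=\iint\psi(z)\psi(w)\log\frac1{|z-w|}\,dz\,dw=\sup_{\|f\|_\nabla\le1}\Big(\int f\psi\Big)^2,\tag{4}$$

where $\|f\|_\nabla^2=\frac1{2\pi}\int|\nabla f|^2$. Modulo additive constants, the law of $h$ is invariant under translations and dilations. We also write $\mu,d$ for the measure and metric of $h$.

We use the following published facts.

**(I1) Defining properties** [DS; GM1, §1.2; GM2]. The measure $\mu$ is the a.s. vague limit of $\mu_\varepsilon=\varepsilon^{\gamma^2/2}e^{\gamma h_\varepsilon(z)}dz$ along $\varepsilon=2^{-j}$. The metric $d$ is a length metric inducing the Euclidean topology. For open $U$, the field $h|_U$ determines $\mu|_U$ and the internal metric of $U$. Adding a continuous function $f$ to $h$ multiplies the area element by $e^{\gamma f}$ and the length element by $e^{\gamma f/\beta}$. Both are preserved by conformal changes of coordinates $h\mapsto h\circ\varphi+Q\log|\varphi'|$. For $\gamma=\sqrt{8/3}$, $d$ is a constant multiple of the Miller–Sheffield metric used in [AKKM]; see [GM1, Corollary 1.4].

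**(I2) Hölder bounds.** There is a deterministic $a>0$ such that, a.s. on each bounded set, $d(z,w)\le C|z-w|^a$ and $\mu(D(z,s))\le Cs^a$. See [DFGPS, Theorem 1.7] and [GRV1, Theorem 2.2]. The latter is stated for the massive field and passes to $h$ by local absolute continuity.

**(I3) Moments** [DFGPS, Theorem 1.9]. The $d$-distance between two fixed disjoint circles has finite moments of all real orders.

**(I4) Gaussian Brascamp–Lieb inequality** [CDP, Theorem 1(i)]. Let $\xi_1,\dots,\xi_m$ be centred, jointly Gaussian vectors. Suppose that $\operatorname{Var}\sum_i\langle\alpha_i,\xi_i\rangle\le p\sum_i\operatorname{Var}\langle\alpha_i,\xi_i\rangle$ for all vectors $\alpha_i$. Then $\mathbf E\prod_i f_i(\xi_i)\le\prod_i\|f_i(\xi_i)\|_p$ for all measurable $f_i\ge0$.

**(I5) The sphere** [DMS, §4.5 and Proposition A.13]. The quantum sphere is defined on a cylinder whose two ends are marked points. Its field is the lateral part of a free field plus an independent radial process. The radial process is continuous and tends to $-\infty$ at both ends. Given that it reaches a level $b$, it continues from its first hitting time as a Brownian motion with drift $\gamma-Q$. Given the unmarked surface, the marked points are independent samples from the normalised area measure. The metric extends continuously to them [GM1, Remark 1.5].

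**(I6) The diffusion** [GRV1, GRV2]. $X$ is the time change of Brownian motion with Revuz measure $\mu$. Its Dirichlet form is $\frac12\int|\nabla f|^2$ on $L^2(\mu)$. The exit time from a domain $U$ satisfies $E_x\tau_U=\int G_U(x,y)\,\mu(dy)$, where $G_U$ is the Brownian Green function.

Call a point of the plane or of $\mathbb S$ *regular* if there are $c,C,r_0>0$ such that the following hold for all $x$ in a neighbourhood of it and all $r<r_0$.

* **(F)** $\mu(D(x,r))\le Cr^a$ in a conformal chart.
* **(V)** $c\,r^\beta L(r)^{-\beta}\le\mu(B(x,r))\le Cr^\beta L(r)^4$.
* **(E)** $\int G_{B(x,r)}(x,y)\,\mu(dy)\ge c\,r^\beta L(r)^{-\beta}$.
* **(H)** Every positive harmonic function $f$ on $B(x,Cr)$ satisfies $f\le Cr^{-1}f(x)$ on $B(x,r)$.

**Proposition 2.** *Almost surely every point is regular, both for $h$ and for the quantum sphere.*

Until Section 6.4 we work with $h$.

## 3. Two elementary lemmas

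Call a random variable *local to* an open set $U$ if it is determined by $h|_U$ modulo additive constants. The first lemma is in the spirit of the checkerboard estimate of [GRS].

**Lemma 3 (decoupling).** *Let $U_1,\dots,U_m$ be translates of dilates of a fixed round annulus, with no point in more than $N$ of them. There is $p<\infty$, depending only on that annulus and $N$, such that*

$$\mathbf E\prod_iF_i\le\prod_i\|F_i\|_p$$

*whenever each $F_i\ge0$ is local to $U_i$.*

*Proof.* Let $\psi_i\in C_c^\infty(U_i)$ have mean zero, and let $\|f\|_\nabla\le1$. By the Poincaré inequality and Sobolev extension, there is $f_i$ such that $f_i-f$ is constant on $U_i$ and $\|f_i\|_\nabla^2\le C\int_{U_i}|\nabla f|^2$. The constant does not depend on $i$, because Dirichlet energy is scale invariant. Hence $\sum_i\|f_i\|_\nabla^2\le CN=:p$. By (4) and Cauchy–Schwarz,

$$\Big(\int f\sum_i\psi_i\Big)^2=\Big(\sum_i\int f_i\psi_i\Big)^2\le p\sum_i\operatorname{Var}(h,\psi_i).$$

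Taking the supremum over $f$ verifies the hypothesis of (I4). This proves the lemma when each $F_i$ depends on finitely many pairings $(h,\psi)$. In general, condition $F_i$ on more and more such pairings, and use martingale convergence, Jensen's inequality and Fatou's lemma. ∎

Dyadic squares are half-open. A square $S$ has centre $z_S$ and side $\ell_S$, and $S_k(z)$ is the square of side $2^{-k}$ containing $z$. A set $P$ *splits* $S$ if $D(z_S,2^{11}\ell_S)$ contains two points of $P$ at distance at least $\ell_S/2$.

The second lemma is a form of the linear size bound for well-separated pair decompositions [CK], proved with nets as in [HM].

**Lemma 4 (counting).** *A finite set $P\subset\mathbb C$ splits at most $C|P|$ dyadic squares.*

*Proof.* Choose increasing sets $P_k\subset P$, $k\in\mathbb Z$, with $P_k$ maximal subject to having pairwise distances at least $2^{-k}$.

Suppose that $P$ splits a square $S$ of side $\ell=2^{-k}$. Each of the two splitting points is at distance less than $\ell/4$ from a point of $P_{k+2}$. These two points of $P_{k+2}$ are distinct and lie in $D(z_S,2^{12}\ell)$, so they are not both in $P_{k-13}$. Charge $S$ to one that is not.

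A point belongs to $P_{k+2}\setminus P_{k-13}$ for at most 15 values of $k$. For each of these it is charged by a bounded number of squares. ∎

## 4. The volume upper bound

As in [AFS], we compute moments by a Cameron–Martin shift. Here we put the $n$ points in $n$ disjoint annuli, which lets us treat all configurations at once.

**Lemma 5.** *Let $V$ be an open disc of Euclidean diameter 1, and put $\omega_n=\sup_{z\in V}\mu(D(z,2^{1-n}))$. Almost surely, for all large $n$ and all Borel sets $K\subset V$,*

$$\mu(K)\le Cn^4(\operatorname{diam}K)^\beta+n\omega_n.$$

*Proof.* Let $n\ge64$ and $\delta=2^{-n}$. Let $Y\subset V^n$ be the open set of $y=(y_1,\dots,y_n)$ with $|y_i-y_j|>\delta$ for all $i\ne j$. Put

$$I_n=\int_Y\big(\operatorname{diam}\{y_1,\dots,y_n\}\big)^{-\beta n}\,\mu^{\otimes n}(dy).$$

Choosing points of $K$ one at a time gives

$$(\mu(K)-n\omega_n)_+^n\le\mu^{\otimes n}(K^n\cap Y)\le(\operatorname{diam}K)^{\beta n}I_n.$$

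By Markov's inequality and Borel–Cantelli, it therefore suffices to prove $\mathbf EI_n\le(Cn^4)^n$.

*Step 1: disjoint annuli.* Fix $y\in Y$. Put $s_1=\delta$ and $s_i=\min_{j<i}|y_i-y_j|$ for $i\ge2$. Go through the powers of two $\ell\le s_i/n$ in decreasing order. Reject $\ell$ if $\ell/2\le|y_j-y_i|\le32\ell$ for some $j\ne i$. Let $\ell_i$ be the first value not rejected. No $\ell\le\delta/n$ is rejected, so $\ell_i\ge\delta/(2n)$.

For each rejected pair $(i,\ell)$, the square of side $\ell$ containing $y_i$ is split by $\{y_1,\dots,y_n\}$. This square contains no $y_j$ with $j<i$, so it determines the pair. By Lemma 4 there are at most $Cn$ rejections in total. Hence

$$\prod_i\ell_i\ge(Cn)^{-n}\prod_is_i.\tag{5}$$

Let $D_i=D(y_i,16\ell_i)$ and $A_i=A(y_i;\ell_i,16\ell_i)$. For $j<i$ and $z\in D_i$,

$$\Big|\frac{|z-y_j|}{|y_i-y_j|}-1\Big|\le\frac{16}n.\tag{6}$$

Since $|y_i-y_j|\notin[\ell_j/2,32\ell_j]$, it follows that $D_i\cap A_j=\emptyset$ for $j<i$. In particular, the annuli $A_i$ are disjoint.

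*Step 2: the Gaussian computation.* Let $w_i$ be the $d$-distance between the circles of radii $2\ell_i$ and $8\ell_i$ about $y_i$. These circles separate $y_i$ from some other $y_j$, so $\operatorname{diam}\{y_1,\dots,y_n\}\ge w_i$. By (I1), the variable

$$F_i(h)=\ell_i^{\gamma Q}\,e^{\gamma h_{4\ell_i}(y_i)}\,w_i^{-\beta}$$

is local to $A_i$, and its law does not depend on $i$, $y$ or $n$. By (I3) it has all moments. Lemma 3 gives $\mathbf E\prod_iF_i\le C^n$.

For $\varepsilon<\delta/(2n)$, put $N_i=h_\varepsilon(y_i)-h_{4\ell_i}(y_i)$. Its variance is $\log(4\ell_i/\varepsilon)$. Up to an additive constant, its covariance with the field is

$$\phi_i(z)=\log\frac{\max(|z-y_i|,4\ell_i)}{\max(|z-y_i|,\varepsilon)}.$$

Let $j<i$. Throughout $D_i$, the function $\phi_j$ is either $0$ or $\log(4\ell_j/|z-y_j|)$. It is thus harmonic there, and the mean value property gives $\operatorname{Cov}(N_i,N_j)=0$. By (6), also $\operatorname{osc}_{A_i}\phi_j\le C/n$.

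For $j>i$ we have $\phi_j=0$ on $A_i$, and $\operatorname{osc}_{A_i}\phi_i\le\log4$. So $\phi=\sum_j\phi_j$ has bounded oscillation on each $A_i$. By (I1), $F_i(h+\gamma\phi)\le CF_i(h)$.

Since $\gamma Q=2+\gamma^2/2$,

$$\varepsilon^{\gamma^2/2}e^{\gamma h_\varepsilon(y_i)}w_i^{-\beta}=2^{\gamma^2}\ell_i^{-2}\,e^{\gamma N_i-\frac{\gamma^2}2\operatorname{Var}N_i}\,F_i(h).$$

The $N_i$ are uncorrelated, so the Cameron–Martin formula and (5) give

$$\mathbf E\prod_i\varepsilon^{\gamma^2/2}e^{\gamma h_\varepsilon(y_i)}w_i^{-\beta}
=2^{\gamma^2n}\Big(\prod_i\ell_i^{-2}\Big)\mathbf E\prod_iF_i(h+\gamma\phi)\le(Cn^2)^n\prod_is_i^{-2}.$$

*Step 3: integration.* Extended by zero outside $Y$, the integrand of $I_n$ is nonnegative and lower semicontinuous. So $I_n$ is at most the lower limit of the same integrals against $\mu_\varepsilon^{\otimes n}$. Fatou's lemma gives

$$\mathbf EI_n\le(Cn^2)^n\int_Y\prod_is_i^{-2}\,dy.$$

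Integrate in the order $y_n,\dots,y_1$, using $s_i^{-2}\le\sum_{j<i}|y_i-y_j|^{-2}$ for $i\ge2$. Each such $i$ contributes at most $2\pi n\log(1/\delta)\le Cn^2$, and $i=1$ contributes at most $4^n$. Thus $\mathbf EI_n\le(Cn^4)^n$. ∎

## 5. Good annuli

For a dyadic square $S$ of side $\ell$, put

$$\Delta_S=D(z_S,4\ell),\qquad K_S=\overline{A(z_S;2\ell,8\ell)},\qquad A_S=A(z_S;\ell,16\ell).$$

We attach three random variables to $S$:

* $\sigma_S$, the diameter of $K_S$ in the internal metric of $A_S$;
* $w_S$, the $d$-distance between the two boundary circles of $K_S$;
* $m_S=\mu(A(z_S;3\ell,5\ell))$.

Given $M\ge1$, call $S$ *good* if

$$\sigma_S\le Mw_S\qquad\text{and}\qquad\sigma_S^\beta\le Mm_S,$$

and *bad* otherwise. By (I1) this event is local to $A_S$, and $q=\mathbf P(S\text{ is bad})$ does not depend on $S$. The three variables are a.s. positive and finite, so $q\to0$ as $M\to\infty$.

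Starting from $S$, subdivide bad squares repeatedly and keep the good ones. Let $T(S)$ be the tree of bad squares met in this way. It is empty if $S$ is good.

**Lemma 6.** *For every $\lambda>0$, $\mathbf Ee^{\lambda|T(S)|}\to1$ as $M\to\infty$, uniformly in $S$.*

*Proof.* If $|T(S)|\ge m$, then some tree $T$ of $m$ dyadic squares rooted at $S$ consists of bad squares. There are at most $16^m$ such trees. Fix one.

Go through its squares from smallest to largest. Select a square $S'$ if $A_{S'}$ misses the annuli of all squares already selected. Let $\mathcal F$ be the selected family. We claim that $|\mathcal F|\ge cm$.

We use the greedy piercing argument for fat sets [EKNS]. Let

$$P=\bigcup_{S'\in\mathcal F}\big(\ell_{S'}\mathbb Z^2\cap D(z_{S'},18\ell_{S'})\big),\qquad\text{so that }|P|\le C|\mathcal F|.$$

For any $S''\in T$, the annulus $A_{S''}$ shares a point with $A_{S'}$ for some $S'\in\mathcal F$ no larger than $S''$. It contains a disc of radius $\ell_{S'}$ with that point on its boundary. Hence $A_{S''}$ contains a point of $P$.

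Now let $S''\in T$ have side $\ell$ and an ancestor in $T$ six generations above it. The annulus of that ancestor lies in $A(z_{S''};18\ell,1070\ell)$, while $A_{S''}\subset D(z_{S''},16\ell)$. Both contain points of $P$, so $P$ splits $S''$. Lemma 4 gives $m\le4^6+C|P|\le C|\mathcal F|$, which proves the claim.

By Lemma 3, all squares of $\mathcal F$ are bad with probability at most $q^{|\mathcal F|/p}$. So $\mathbf P(|T(S)|\ge m)\le(16q^c)^m$ with $c$ independent of $M$. The lemma follows. ∎

For $x\in\mathbb C$, let $\mathcal W_k(x)$ be the set of dyadic squares of side $2^{-k}$ whose centres are at distance between $40\cdot2^{-k}$ and $110\cdot2^{-k}$ from the centre of $S_k(x)$. Its cardinality is an absolute constant. Put

$$Z_k(x)=\mathbf 1\{S_k(x)\text{ is bad}\}+\sum_{S\in\mathcal W_k(x)}|T(S)|.$$

**Lemma 7.** *For every $\eta>0$ there is $M$ such that, almost surely, for each bounded set $V$ and all large $n$,*

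$$\sum_{k=1}^nZ_k(x)\le\eta n\qquad\text{for all }x\in V.$$

*Proof.* The variable $Z_k(x)$ is local to $A(z_{S_k(x)};2^{-k},128\cdot2^{-k})$. For fixed $x$, no point lies in more than ten of these annuli. Let $p$ be the corresponding exponent in Lemma 3, and choose $\lambda$ with $e^{\lambda\eta}=16$.

By Lemma 6 and Hölder's inequality, $\|e^{\lambda Z_k(x)}\|_p\le2$ when $M$ is large. Lemma 3 and Markov's inequality then give

$$\mathbf P\Big(\sum_{k=1}^nZ_k(x)>\eta n\Big)\le8^{-n}.$$

The sum depends on $x$ only through $S_n(x)$, and $O(4^n)$ such squares meet $V$. Apply a union bound and Borel–Cantelli. ∎

## 6. Proof of Proposition 2

Let $\eta\in(0,1)$ be a deterministic constant, to be fixed in Section 6.3, and take $M$ from Lemma 7. Fix a field for which the almost sure statements above hold. Let $u$ range over a bounded set, let $r$ be small, and put

$$U=B(u,4Mr),\qquad n=\big\lceil a^{-1}(\beta+2)\log_2(1/r)\big\rceil.$$

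The Euclidean diameter of $U$ tends to zero with $r$, uniformly in $u$. By (I2), every disc of radius $100\cdot2^{-n}$ centred in $D(u,1)$ has $d$-diameter and mass at most $r^{\beta+1}$.

Property (F) is part of (I2). The upper bound in (V) is Lemma 5 with this $n$, applied to finitely many discs $V$.

### 6.1. Covering a path

Let $\Gamma$ be any path in $\overline{B(u,r)}$ from $u$ to a point $v\ne u$. We first note that

$$\text{if $S$ is good and $\Gamma$ meets both boundary circles of $K_S$, then }K_S\subset U.\tag{7}$$

Indeed, in that case $w_S\le2r$, so $\operatorname{diam}K_S\le\sigma_S\le2Mr$.

Let $\Delta_u,\Delta_v$ be the open discs of radius $50\cdot2^{-n}$ about $u,v$. Consider $z\in\Gamma$ outside both. Let $x\in\{u,v\}$ be an endpoint nearest to $z$ in the Euclidean metric, and choose $k\in[1,n]$ with

$$50\le2^k|z-x|<100.$$

Then $S_k(z)\in\mathcal W_k(x)$. Let $S$ be the largest good dyadic square with $z\in S\subset S_k(z)$. It exists because $T(S_k(z))$ is finite. We say that $S$ has *type* $(x,k)$.

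Let $\mathcal G$ be the family of squares obtained in this way. It has three properties.

**(a)** There are at most $C(1+Z_k(x))$ squares of type $(x,k)$, with $C$ absolute. Indeed, each is a member of $\mathcal W_k(x)$ or a child of a square counted by $Z_k(x)$. By Lemma 7, $|\mathcal G|\le Cn$.

**(b)** If $S$ has type $(x,k)$, then $\partial\Delta_S\subset A(x;45\cdot2^{-k},105\cdot2^{-k})$. The path $\Gamma$ meets $S$ and has both endpoints outside $D(z_S,16\ell_S)$. So it meets $\partial\Delta_S$, and $K_S\subset U$ by (7).

**(c)** For every continuous function $\phi$ on $U$,

$$|\phi(u)-\phi(v)|\le\operatorname{osc}_{\overline{\Delta_u}}\phi+\operatorname{osc}_{\overline{\Delta_v}}\phi+\sum_{S\in\mathcal G}\operatorname{osc}_{\partial\Delta_S}\phi.\tag{8}$$

To prove (c), note that the discs $\Delta_u$, $\Delta_v$ and $\Delta_S$, $S\in\mathcal G$, cover $\Gamma$. Discard every disc contained in another; $\Delta_u$ and $\Delta_v$ remain. Since $\Gamma$ is connected, there is a chain of distinct remaining discs from $\Delta_u$ to $\Delta_v$ in which consecutive discs intersect. If two discs intersect and neither contains the other, their boundary circles intersect. The triangle inequality now gives (8).

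### 6.2. Lower bounds on volume and exit time

Suppose that $d(u,v)=r$, and apply (8) to $\phi=d(u,\cdot)$. This gives $\sum_{S\in\mathcal G}\sigma_S\ge r/2$. By (a), some $S\in\mathcal G$ has $\sigma_S\ge cr/n$. Since $S$ is good, it satisfies

$$K_S\subset U,\qquad m_S\ge c(r/n)^\beta,\tag{9}$$

with $c$ independent of $\Gamma$. In particular $\mu(U)\ge c(r/n)^\beta$.

Let $\Sigma$ be the union of the circles $\partial\Delta_S$ over all dyadic squares satisfying (9). By (I2) this is a finite union. We have just shown that every path from $u$ meets $\Sigma$ by the time it leaves $B(u,r)$. So Brownian motion from $u$ hits $\Sigma$ before leaving $U$.

For $z\in\partial\Delta_S$, the Green function of the interior of $K_S$ with pole $z$ is at least an absolute constant on $A(z_S;3\ell_S,5\ell_S)$. The strong Markov property therefore gives

$$\int G_U(u,y)\,\mu(dy)\ge\inf_{z\in\Sigma}\int G_U(z,y)\,\mu(dy)\ge c(r/n)^\beta.$$

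Replacing $4Mr$ by $r$ proves (E) and the lower bound in (V).

### 6.3. The Harnack inequality

Let $f$ be positive and harmonic on $U$, and let $v\in B(u,r)\setminus\{u\}$. Join $u$ to $v$ by a path $\Gamma\subset B(u,r)$, and apply (8) to $\phi=\log f$.

The sets $K_S$ and the doubles of $\Delta_u,\Delta_v$ lie in $U$. By the classical Harnack inequality, every term on the right of (8) is at most an absolute constant. We show that most terms are much smaller.

For an integer $J\ge5$, let $\epsilon(J)$ be the supremum of $\operatorname{osc}_{A(0;45,105)}\log g$ over positive harmonic functions $g$ on $A(0;3\cdot2^{-J},6\cdot2^J)$. Then $\epsilon(J)\to0$ as $J\to\infty$. Otherwise Harnack's compactness theorem would give a nonconstant positive harmonic function $g$ on $\mathbb C\setminus\{0\}$, and $g\circ\exp$ would contradict Liouville's theorem.

Call a type $(x,k)$ *calm* if

1. $J<k\le n-J$;
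2. $Z_j(x)=0$ whenever $|j-k|\le J$;
3. $\Gamma\not\subset D(x,50\cdot2^{J-k})$.

For a calm type and $|j-k|\le J$, the square $S_j(x)$ is good and $\Gamma$ crosses $K_{S_j(x)}$. By (7),

$$\{z:3\le2^j|z-x|\le6\}\subset K_{S_j(x)}\subset U.$$

Thus $f$ is harmonic on $A(x;3\cdot2^{-k-J},6\cdot2^{-k+J})$. By (b), each square of this type contributes at most $\epsilon(J)$ to (8).

For each endpoint $x$, at most $2J$ values of $k$ fail condition 1. By Lemma 7, at most $(2J+1)\eta n$ further values fail condition 2. A type can occur only if $\Gamma\not\subset D(x,50\cdot2^{-k})$, so at most $J$ occurring types fail condition 3. By (a) and Lemma 7, at most $C(J\eta n+J)$ squares have a type that is not calm. Therefore

$$|\log f(u)-\log f(v)|\le C_0\big(\epsilon(J)n+J\eta n+J\big),$$

where $C_0$ is absolute.

We have $n\le C_1\log(1/r)$ with $C_1$ depending only on $\gamma$. Fix $J$, and then $\eta$, so that $C_0C_1(\epsilon(J)+J\eta)\le1$. This gives $f(v)\le e^{C_0J}r^{-1}f(u)$, which is (H). Proposition 2 is proved for $h$.

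### 6.4. The sphere

Regularity is a local, conformally invariant property. It is unaffected by adding a constant to the field, so it does not matter whether the area of the sphere is fixed.

Condition the radial process to reach a level $b\in\mathbb Z$. Map the half-cylinder after its first hitting time to the punctured unit disc by the exponential map. By (I5), the resulting field has the law of $h-\gamma\log|\cdot|+b$ there. By Cameron–Martin, on every relatively compact open subset of the punctured disc this law is absolutely continuous with respect to that of $h$. So all points of the half-cylinder are a.s. regular.

Letting $b\to-\infty$ shows that all unmarked points are regular. The set of irregular points is thus $\mu$-null, and it depends only on the unmarked surface. By (I5) it a.s. contains neither marked point, so it is empty. ∎

## 7. Proof of Theorem 1

Fix a sphere on which every point is regular. By compactness, (F), (V), (E) and (H) hold with uniform constants. From now on the argument is deterministic. The spectral setup follows [MRVZ], and the iteration of exit times and the final chaining are classical; see [Ba].

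### 7.1. Consequences of the logarithmic Green function

Let $k(x,y)=\frac1\pi\log(2/|x-y|)$, where $|x-y|$ is the chordal distance. This is a Green function for $-\frac12\Delta$ on the round sphere. Summing (F) over dyadic annuli shows that $\sup_x\int k(x,y)^2\mu(dy)<\infty$. Splitting the integral at $|x-y|=s$ shows in the same way that, for $f\ge0$ and $0<s\le1$,

$$\int k(x,y)f(y)\,\mu(dy)\le CL(s)\int f\,d\mu+Cs^{a/2}\|f\|_\infty.\tag{10}$$

A small $d$-ball lies in a hemisphere, so its Green function is at most $k$. Take $f=\mathbf 1_{B(x,r)}$ and $s=r^{2\beta/a}$ in (10). By (V), for small $r$,

$$\sup_yE_y\tau_{B(x,r)}\le Cr^\beta L(r)^5.\tag{11}$$

Next we prove

$$p_t(x,y)+t\,|\partial_tp_t(x,y)|\le Ct^{-1}L(t)\qquad(0<t\le1).\tag{12}$$

By Mercer's theorem, $p_t(x,y)=\sum_{j\ge0}e^{-\lambda_jt}\varphi_j(x)\varphi_j(y)$ with continuous orthonormal eigenfunctions. Here $\varphi_0$ is constant, $\lambda_0=0$, and $\lambda_j>0$ for $j\ge1$. For $j\ge1$ we have $-\frac12\Delta\varphi_j=\lambda_j\varphi_j\mu$ weakly and $\int\varphi_j\,d\mu=0$. Hence

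$$\frac{\varphi_j(x)}{\lambda_j}=\int g(x,y)\varphi_j(y)\,\mu(dy),\qquad g(x,y)=k(x,y)-\frac1{\mu(\mathbb S)}\int k(z,y)\,\mu(dz).$$

Since $|g|\le k+C$, Bessel's inequality gives $\sum_{j\ge1}\lambda_j^{-2}\varphi_j(x)^2\le C$. This yields the crude bound $p_t\le Ct^{-2}$. Now use $e^{-2\lambda t}\le e^{-\lambda t}/(\lambda t)$, and then (10) with $s=t^{4/a}$:

$$p_{2t}(x,x)-\frac1{\mu(\mathbb S)}\le\frac1t\int g(x,y)\Big(p_t(x,y)-\frac1{\mu(\mathbb S)}\Big)\mu(dy)\le\frac{CL(t)}t.$$

Cauchy–Schwarz in the eigenfunction expansion, together with $t\lambda e^{-\lambda t}\le2e^{-\lambda t/2}$, gives (12).

### 7.2. The upper bound and the diagonal lower bound

For $0<R\le\operatorname{diam}\mathbb S$ and $t>0$, put

$$\Phi=(R^\beta/t)^{1/(\beta-1)},\qquad\Lambda=\log(e+R/t),\qquad\kappa_0=\beta+14.$$

We claim that

$$P_x(\tau_{B(x,R)}\le t)\le C\exp(-c\,\Phi\Lambda^{-\kappa_0}).\tag{13}$$

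Let $r$ be small and $\tau=\tau_{B(x,r)}$. Take $s=cr^\beta L(r)^{-\beta}$ with $c$ small. By (E), the Markov property and (11),

$$2s\le E_x\tau\le s+Cr^\beta L(r)^5\,P_x(\tau>s).$$

So $P_x(\tau>s)\ge cL(r)^{-\beta-5}$, and therefore $E_xe^{-\tau/s}\le\exp(-cL(r)^{-\beta-5})$ for every $x$.

To leave $B(x,R)$, the process must make at least $\lfloor R/r\rfloor$ successive displacements of size $r$. The strong Markov property and Markov's inequality give

$$P_x(\tau_{B(x,R)}\le t)\le C\exp\big(Ct\,r^{-\beta}L(r)^\beta-cR\,r^{-1}L(r)^{-\beta-5}\big).$$

If $R/t$ is large, take $r=(t/R)^{1/(\beta-1)}\Lambda^9$. Then $r$ is small and $L(r)\asymp\Lambda$, so the exponent is at most $C\Phi\Lambda^{-8\beta}-c\Phi\Lambda^{-\beta-14}$. Since $\beta>2$, we have $8\beta>\beta+14$, and (13) follows. If $R/t$ is bounded, so is $\Phi$, and (13) holds after enlarging $C$.

*Proof of (1).* For $u=v$ use (12). Otherwise let $R=d(u,v)$. Every point is at distance at least $R/2$ from $u$ or from $v$. The semigroup property and symmetry give

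$$p_t(u,v)\le2\,\|p_{t/2}\|_\infty\sup_xP_x(\tau_{B(x,R/2)}\le t/2).$$

Now apply (12) and (13). ∎

*Proof of (3).* Take $R=t^{1/\beta}L(t)^{\kappa_0}$. For small $t$, (13) gives $P_u(X_{t/2}\in B(u,R))\ge\frac12$. By Cauchy–Schwarz and (V),

$$p_t(u,u)=\int p_{t/2}(u,y)^2\mu(dy)\ge\frac1{4\mu(B(u,R))}\ge c\,t^{-1}L(t)^{-\kappa_1},\tag{14}$$

where $\kappa_1=\beta\kappa_0+4$. For the remaining $t\le\frac12$, use $p_t(u,u)\ge1/\mu(\mathbb S)$. ∎

### 7.3. The off-diagonal lower bound

When $t$ is much larger than $R^\beta$, the right side of (2) is close to 1. We therefore need a near-diagonal bound with no loss, and this is what (H) provides. Put

$$\kappa_2=(\kappa_1+9)/\beta,\qquad\rho(t)=t^{1/\beta}L(t)^{-\kappa_2}.$$

**Lemma 8.** *For all small $t$, $p_t(u,v)\ge1$ whenever $d(u,v)<\rho(t)$.*

*Proof.* Write $L=L(t)$ and $\theta=tL^{-\kappa_1-2}$. Let $U=B(u,C\rho(t))$, with $C$ as in (H), and let $\tau=\tau_U$. By (11), $\sup_wE_w\tau\le C\theta L^{-2}$. Markov's inequality, iterated with the Markov property, gives

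$$\sup_wP_w(\tau>\theta)\le2e^{-cL^2}\le t.$$

Define

$$F(z)=\min_{t-\theta\le s\le t}p_s(z,v),\qquad f(w)=E_wF(X_\tau).$$

Then $f$ is nonnegative and harmonic on the connected open set $U$.

The process $p_{t-s}(X_s,v)$, $0\le s\le\theta$, is a bounded martingale. So

$$p_t(w,v)=E_w\,p_{t-\tau\wedge\theta}(X_{\tau\wedge\theta},v).$$

By (12), the event $\{\tau>\theta\}$ contributes at most $CL$ to this expectation and to $f(w)$. On $\{\tau\le\theta\}$, the derivative bound in (12) gives

$$0\le p_{t-\tau}(X_\tau,v)-F(X_\tau)\le C\theta t^{-2}L.$$

Hence, for all $w\in U$,

$$f(w)-CL\le p_t(w,v)\le f(w)+CL+Ct^{-1}L^{-\kappa_1-1}.$$

At $w=v$, the right inequality and (14) give $f(v)\ge ct^{-1}L^{-\kappa_1}$. At $w=u$, the left inequality and (H) then give

$$p_t(u,v)\ge c\rho(t)f(v)-CL\ge c\,t^{-1+1/\beta}L^{-\kappa_1-\kappa_2}-CL.$$

This exceeds 1 for small $t$. ∎

*Proof of (2).* Let $R=d(u,v)$ and $t<c_0R$, with $c_0$ small. Since $R\le\operatorname{diam}\mathbb S$, the time $t$ is small. Let $N$ be the least positive integer with $3R/N\le\rho(t/N)$. It exists because $N\rho(t/N)\to\infty$.

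Divide a geodesic from $u$ to $v$ into $N$ equal parts, at points $x_1,\dots,x_{N-1}$. In the Chapman–Kolmogorov formula, restrict the $i$-th intermediate point to $B(x_i,\rho(t/N)/3)$. By Lemma 8, every factor $p_{t/N}$ is then at least 1. By (V), each of these balls has mass at least $(t/N)^2$. Hence

$$p_t(u,v)\ge(t/N)^{2(N-1)}.\tag{15}$$

If $N=1$, this proves (2). Otherwise put $s=t/(N-1)$. The minimality of $N$ gives

$$s^{-(\beta-1)/\beta}<3(R/t)L(s)^{\kappa_2}.$$

Since $s\le t$ is small, this implies $L(s)\le C\log(R/t)$. Substituting this back and using $\beta/(\beta-1)<2$, we get

$$N-1=t/s\le C\,(R^\beta/t)^{1/(\beta-1)}\log^{2\kappa_2}(R/t).$$

Also $\log(N/t)\le\log(2/s)\le C\log(R/t)$. So (15) yields

$$-\log p_t(u,v)\le C\,(R^\beta/t)^{1/(\beta-1)}\log^{2\kappa_2+1}(R/t).$$

For $c_0$ small enough, $C\le\log(R/t)$. This proves (2) with exponent $2\kappa_2+2$. ∎

Taking $\kappa=\max(\kappa_0,\kappa_1,2\kappa_2+2)$ completes the proof of Theorem 1.
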